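\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\bf Log-concave eigenfunctions in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P15, 35B50, 32U05, 52A55, 58J50}

\begin{abstract}
We prove that the first Dirichlet eigenfunction of a bounded horoconvex domain in $\bH^n$, $n\ge3$, is log-concave, whatever the diameter. It is enough that the domain be convex and its boundary have nonnegative sectional curvature, and this curvature bound is sharp.
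\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded convex domain in the hyperbolic space $\bH^n$ of curvature $-1$, let $\lambda_1<\lambda_2$ be its lowest Dirichlet eigenvalues, and $u>0$ an eigenfunction for $\lambda_1$. When is $\log u$ concave along geodesics? In Euclidean space it always is, by a theorem of Brascamp and Lieb \cite{BL76}, and so it is on the sphere \cite{LW87}. This fact underlies lower bounds for the gap $\lambda_2-\lambda_1$, see \cite{S+85}. In hyperbolic space convexity does not suffice. Shih \cite{S89} found a counterexample, and Bourni, Clutterbuck, Nguyen, Stancu, Wei, and Wheeler \cite{B+22} showed that convex domains of a given diameter can have an arbitrarily small gap.

Attention has therefore turned to horoconvex domains, those whose closure is an intersection of closed horoballs \cite{NSW22, KT24}. When the boundary is of class $C^2$, horoconvexity means that its principal curvatures $\kappa_1,\dots,\kappa_{n-1}$ are at least $1$. Wei and Xiao \cite{WX25} proved a strong form of log-concavity for horoconvex domains of restricted diameter. For $n=2$ log-concavity without this restriction is in a recent preprint of Dai, Ennis, Nguyen, and Wei \cite{D+26}. To our knowledge the problem has remained open for $n\ge3$. We solve it here, under a weaker assumption and with a stronger conclusion.

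If $\vp$ is a $C^2$ function on an open subset of $\bH^n$, and $X,Y$ are tangent vectors at one of its points, put
\begin{equation}\label{Lam}
\Lambda\vp(X,Y)=\nabla^2\vp(X,X)+\nabla^2\vp(Y,Y)-2|X\wedge Y\wedge\nabla\vp|.
\end{equation}
The norm in the last term is the volume of the parallelepiped spanned by the three vectors. We call $\vp$ {\sl $\Lambda$-convex} if $\Lambda\vp\ge0$, and {\sl strictly} so if $\Lambda\vp(X,Y)>0$ whenever $(X,Y)\neq(0,0)$. Taking $Y=0$ shows that $\Lambda$-convex functions are convex.

\begin{thm}\label{main}
Let $n\ge3$ and let $\Omega\subset\bH^n$ be a bounded convex domain. Suppose either that $\Omega$ is horoconvex, or that $\partial\Omega$ is of class $C^2$ and $\kappa_i\kappa_j\ge1$ for $i\ne j$. Then $-\log u$ is $\Lambda$-convex. In particular, $u$ is strictly log-concave, and its regular level sets again satisfy $\kappa_i\kappa_j\ge1$.
\end{thm}

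By the Gauss equation, $\kappa_i\kappa_j\ge1$ says that the hypersurface has nonnegative sectional curvature. This allows long thin domains, which are far from horoconvex. The constant $1$ is the exact threshold, for log-concavity as well as for the gap:

\begin{thm}\label{gap}
If $\Omega$ is as in Theorem \ref{main} and has diameter $d$, then
\begin{equation}\label{gapest}
\lambda_2-\lambda_1\ge\frac{\pi^2}{d^2}\,e^{-(n-1)d^2/8}.
\end{equation}
But if $n\ge 3$ and $0<\theta<1$, there are smoothly bounded convex domains in $\bH^n$ of diameter at most $5$, with $\kappa_i\kappa_j\ge\theta$ for $i\ne j$, on which $\lambda_2-\lambda_1$ is arbitrarily small and $u$ has a nonconvex superlevel set.
\end{thm}

For horoconvex domains a lower bound in terms of $d$ is due to Khan and Tuerkoen \cite{KT24}, and the authors of \cite{D+26} have announced one of order $d^{-3}$ for large $d$. We make no claim that the dependence on $d$ in \eqref{gapest} is optimal.

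The notion of $\Lambda$-convexity comes from complex analysis. Lempert \cite{L26} proves that the hermitian ellipsoids inscribed in a pseudoconvex domain form a convex subset of the symmetric space of all such ellipsoids. He does so by extending a geodesic $A^t$ to the holomorphic curve $A^s$, $s\in\bC$, along which plurisubharmonic functions are subharmonic. Now $\bH^3=\SL(2,\bC)/\SU(2)$ is the space of ellipsoids of fixed volume in $\bC^2$, and those inscribed in a cylinder $\{|\ell|<1\}$, $\ell$ a linear form, make up a horoball. So horoconvex sets in $\bH^3$ are among the sets of \cite{L26}. They are convex because they are pseudoconvex on the group, and it is this stronger property that we will pass on to the eigenfunction. Indeed, \eqref{Lam} is the Levi form of $\SL(2,\bC)$, applied on all totally geodesic copies of $\bH^3$ in $\bH^n$. Unlike convexity, it obeys a maximum principle:

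\begin{thm}\label{key}
Let $n\ge3$, and let $\vp,V$ be smooth functions on an open subset of $\bH^n$ such that $\Delta\vp-|\nabla\vp|^2+V$ is constant. If $\vp$ is $\Lambda$-convex and $V$ is strictly $\Lambda$-convex, then $\vp$ is strictly $\Lambda$-convex.
\end{thm}

The relation between invariant plurisubharmonic functions on a complex group and geodesic convexity goes back at least to Loeb \cite{L85}. That such functions should behave well in a Brascamp--Lieb type theorem is suggested by Berndtsson's complex Pr\'ekopa theorem \cite{B98}, although we do not use it. From Theorem \ref{key} we get to Theorem \ref{main} by the continuity method, as in \cite{S+85}. The same argument applies to the space of ellipsoids in $\bC^m$, which has higher rank when $m\ge3$; this is the subject of section 6. Our method says nothing about $\bH^2$.

\section{Plurisubharmonic functions of ellipsoids}

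Let $G=\SL(m,\bC)$, $K=\SU(m)$, and $\pi:G\to M=G/K$ the projection. We give $M$ a $G$-invariant metric. If $B\subset\bC^m$ is the unit ball, $gK\mapsto gB$ identifies $M$ with the space of hermitian ellipsoids that have the same volume as $B$. Any $Z$ in the Lie algebra $\fg$ of $G$ defines a Killing field on $M$, also denoted $Z$. For $x\in M$ let $\fp_x\subset\fg$ be $i$ times the Lie algebra of the stabilizer of $x$. Then $\fg=\fp_x\oplus i\fp_x$, evaluation at $x$ identifies $\fp_x$ with $T_xM$, and the geodesics through $x$ are $e^{tX}x$, $X\in\fp_x$. Put
\[
L_Z\vp=Z^2\vp+(iZ)^2\vp,
\]
where $iZ$ is the Killing field of the element $iZ\in\fg$.

\begin{prop}\label{levi}
Let $\vp$ be a $C^2$ function on an open subset of $M$. Then $\vp\circ\pi$ is plurisubharmonic if and only if $L_Z\vp\ge0$ for all $Z\in\fg$. In this case $\vp$ is convex, and if $L_Z\vp(x)=0$, then $x$ is a critical point of both $Z\vp$ and $(iZ)\vp$.
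\end{prop}

\begin{proof}
The number $L_Z\vp(\pi g)$ is the Laplacian of $s\mapsto\vp\circ\pi(e^{sZ}g)$ at $0\in\bC$. The curves $e^{sZ}g$ are holomorphic and realize all tangent vectors at $g$, whence the first claim. If $X\in\fp_x$, then $e^{i\tau X}$ fixes $x$ for real $\tau$. So the subharmonic function $\vp(e^{sX}x)$ depends on $\operatorname{Re}s$ only, and is therefore convex. This is the infinitesimal form of the argument of \cite[section 2]{L26}.

Next, $q(Z)=L_Z\vp(x)$ is a nonnegative real quadratic form on $\fg$. Since $[Z,Z']+[iZ,iZ']=0$, the associated bilinear form is
\[
q(Z,Z')=\big(Z'Z\vp+(iZ')(iZ)\vp\big)(x).
\]
For $Z'\in\fp_x$ the field $iZ'$ vanishes at $x$, and $q(Z,Z')=Z'Z\vp(x)$. If $q(Z)=0$ then $q(Z,\cdot)=0$, so $x$ is critical for $Z\vp$. The same applies to $iZ$, as $q(iZ)=q(Z)$.
\end{proof}

We now turn to $\bH^n$, $n\ge3$, realized as a sheet of the hyperboloid $\la x,x\ra=-1$ in Minkowski space $\bR^{n,1}$. Its Killing fields are $y\mapsto Zy$, $Z\in\mathfrak{so}(n,1)$. Differentiating $Z\vp=\la\nabla\vp,Zy\ra$ we find that at a point $y$, for $v\in T_y\bH^n$,
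\begin{equation}\label{kill}
v(Z\vp)=\nabla^2\vp(v,Zy)+\la\nabla\vp,Zv\ra,\qquad Z^2\vp=\nabla^2\vp(Zy,Zy)+\la\nabla\vp,Z^2y\ra.
\end{equation}

Fix $x\in\bH^n$. For $X\in T_x\bH^n$ define $T_X\in\mathfrak{so}(n,1)$ by $T_Xv=\la X,v\ra x-\la x,v\ra X$. Let $W\subset T_x\bH^n$ be an oriented three dimensional subspace, and $\Sigma=\bH^n\cap(\bR x\oplus W)$ the totally geodesic submanifold tangent to it. For $X\in W$ let $R_Xv=X\times v$ if $v\in W$, and $R_Xv=0$ if $v\perp W$. Then for $X,Y\in W$
\[
[R_X,R_Y]=R_{X\times Y},\qquad [R_X,T_Y]=T_{X\times Y},\qquad [T_X,T_Y]=-R_{X\times Y}.
\]
So if we declare $iR_X=T_X$, the operators $T_X+R_Y$ form a complex Lie algebra $\approx\mathfrak{sl}(2,\bC)$. This is how $\Sigma$ is identified with $\SL(2,\bC)/\SU(2)$. Note that these operators define Killing fields on all of $\bH^n$. With
\begin{equation}\label{ZZ}
Z=T_X+R_Y,\qquad iZ=T_Y-R_X,
\end{equation}
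we have
\begin{equation}\label{Zx}
Zx=X,\qquad (iZ)x=Y,\qquad Z^2x+(iZ)^2x=\big(|X|^2+|Y|^2\big)x-2X\times Y.
\end{equation}

\begin{prop}\label{sigma}
A $C^2$ function $\vp$ on an open subset of $\bH^n$ is $\Lambda$-convex if and only if its restriction to every three dimensional totally geodesic $\Sigma$ lifts to a plurisubharmonic function on $\SL(2,\bC)$.
\end{prop}

\begin{proof}
By \eqref{kill} and \eqref{Zx},
\begin{equation}\label{LZ}
L_Z\vp(x)=\nabla^2\vp(X,X)+\nabla^2\vp(Y,Y)-2\la\nabla\vp,X\times Y\ra\ge\Lambda\vp(X,Y).
\end{equation}
Equality holds if $W$ contains $\nabla\vp$ and is suitably oriented. It remains to apply Proposition \ref{levi}.
\end{proof}

It is clear from \eqref{Lam} that $\Lambda(\vp+\psi)\ge\Lambda\vp+\Lambda\psi$, and that a convex nondecreasing $C^2$ function of a $\Lambda$-convex function is $\Lambda$-convex. Given $o\in\bH^n$, let $r$ be the distance to $o$ and
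\begin{equation}\label{chi}
\chi=\cosh r-1.
\end{equation}
The Hessian of $\chi$ is $\cosh r$ times the metric, and $|\nabla\chi|=\sinh r$. Hence $\chi$ is strictly $\Lambda$-convex.

\begin{prop}\label{def}
If $\Omega$ is as in Theorem \ref{main}, there is a $\Lambda$-convex $C^2$ function $f\ge0$ on $\bH^n$ whose zero set is $\overline\Omega$.
\end{prop}

\begin{proof}
Suppose first that $b$ is a $C^2$ function with $|\nabla b|=1$, whose level sets have a nonnegative second fundamental form $\mathrm{II}$, with $\kappa_i\kappa_j\ge1$ for $i\neq j$. Let $X',Y'$ be the projections of $X,Y$ on the level set. As the eigenvalues of $\bigwedge^2\mathrm{II}$ are the $\kappa_i\kappa_j$,
\[
\nabla^2b(X,X)\,\nabla^2b(Y,Y)=\mathrm{II}(X',X')\,\mathrm{II}(Y',Y')\ge|X'\wedge Y'|^2=|X\wedge Y\wedge\nabla b|^2.
\]
Therefore $b$ is $\Lambda$-convex.

If $\Omega$ is horoconvex, $\overline\Omega$ is the intersection of countably many horoballs $\{b_j\le0\}$. Here the $b_j$ are Busemann functions, whose level sets have all principal curvatures $1$. We take $f=\sum2^{-j}\max(b_j,0)^3$. The series converges locally in $C^2$, because $b_j\le\operatorname{dist}(\cdot,\Omega)$ and the first two derivatives of $b_j$ are bounded independently of $j$.

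If $\partial\Omega$ is of class $C^2$, then so is $b=\operatorname{dist}(\cdot,\Omega)$ off $\overline\Omega$. The principal curvatures of its level sets are $(\kappa_i+\tau)/(1+\kappa_i\tau)$, where $\tau=\tanh b$ and the $\kappa_i$ refer to $\partial\Omega$. They are bounded, and their pairwise products are $\ge1$, since
\[
(\kappa_i+\tau)(\kappa_j+\tau)-(1+\kappa_i\tau)(1+\kappa_j\tau)=(\kappa_i\kappa_j-1)(1-\tau^2).
\]
We take $f=b^3$.
\end{proof}

\section{The proof of Theorem \ref{key}}

We start with an observation valid on any Riemannian manifold.

\begin{prop}\label{obs}
Suppose $\vp,V$ are smooth and $\Delta\vp-|\nabla\vp|^2+V$ is constant. Let $Z_j$ be finitely many Killing fields, $L=\sum Z_j^2$, and $Q=L\vp$. Suppose that at a point $x$
\begin{equation}\label{three}
\nabla(Z_j\vp)=0\ \text{ for all }j,\qquad\la\nabla\vp,\nabla Q\ra=0,\qquad\Delta Q\ge0.
\end{equation}
Then $LV(x)\le0$.
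\end{prop}

\begin{proof}
A Killing field $Z$ commutes with $\Delta$, and $Z\la\nabla\vp,\nabla\psi\ra=\la\nabla Z\vp,\nabla\psi\ra+\la\nabla\vp,\nabla Z\psi\ra$. Applying $L$ to the equation we obtain
\[
\Delta Q-2\la\nabla\vp,\nabla Q\ra-2\sum|\nabla Z_j\vp|^2+LV=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Suppose $\vp$ fails to be strictly $\Lambda$-convex at $x$. We will produce an operator $L$ that satisfies \eqref{three} and $LV(x)>0$, which is impossible. Write $p=\nabla\vp(x)$ and $A=\nabla^2\vp(x)\ge0$. There are two cases.

\medskip
{\sl Case 1: $A(X,X)=0$ for a unit vector $X$.} Then $A(X,\cdot)=0$. Letting $\ve\to0$ in $\Lambda\vp(X,\ve Y)\ge0$ gives $X\wedge Y\wedge p=0$ for every $Y$. Since $n\ge3$, $p$ is a multiple of $X$.

Let $P\subset T_x\bH^n$ be the orthogonal complement of $X$. Choose an orthonormal basis of $P$, and let $S_{jk}\in\mathfrak{so}(n,1)$, $j<k$, generate the unit speed rotations of its coordinate planes. The operator
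\[
L=T_X^2+\frac1{n-2}\sum_{j<k}S_{jk}^2
\]
is independent of the basis. By \eqref{kill}, $x$ is a critical point of $T_X\vp$ and of each $S_{jk}\vp$. Also
\[
Q(x)=A(X,X)=0,\qquad LV(x)=\nabla^2V(X,X)>0.
\]
So it suffices to show that $Q\ge0$ near $x$.

Let $\gamma=x\cosh t+X\sinh t$ and $\gamma'=x\sinh t+X\cosh t$. Any point can be written $y=\gamma\cosh r+\omega\sinh r$, with $r\ge0$ and a unit vector $\omega\in P$. Complete $\omega$ to an orthonormal basis $\omega,f_1,\dots,f_{n-2}$ of $P$. The vectors $\gamma'$, $f_k$, and $N=\gamma\sinh r+\omega\cosh r$ are orthonormal in $T_y\bH^n$. We have $T_Xy=\gamma'\cosh r$ and $T_X^2y=\gamma\cosh r$. The generator $S$ that takes $\omega$ to $f_k$ satisfies $Sy=f_k\sinh r$ and $S^2y=-\omega\sinh r$, and the generators not involving $\omega$ annihilate $y$. Finally, at $y$,
\[
\la\nabla\vp,\gamma\ra=-\sinh r\,\la\nabla\vp,N\ra,\qquad\la\nabla\vp,\omega\ra=\cosh r\,\la\nabla\vp,N\ra.
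\]
Hence by \eqref{kill}
\begin{align*}
Q(y)&=\frac1{n-2}\sum_k\Big(\cosh^2r\,\nabla^2\vp(\gamma',\gamma')+\sinh^2r\,\nabla^2\vp(f_k,f_k)-2\cosh r\sinh r\,\la\nabla\vp,N\ra\Big)\\
&\ge\frac1{n-2}\sum_k\Lambda\vp(\gamma'\cosh r,f_k\sinh r)\ge0.
\end{align*}

\medskip
{\sl Case 2: $A$ is positive definite.} Choose $(X,Y)\ne(0,0)$ with $\Lambda\vp(X,Y)=0$. Then $X,Y,p$ are independent. Since $\Lambda\vp$ is unchanged when $(X,Y)$ is replaced by $(X\cos t-Y\sin t,X\sin t+Y\cos t)$, we can arrange that $X\perp Y$. Let $W$ be the span of $X,Y,p$, oriented so that
\[
\nu=\la p,N\ra>0,\qquad\text{where }N=\frac{X\times Y}{|X||Y|}.
\]
We take $L=L_Z$, with $Z$ as in \eqref{ZZ}. By \eqref{LZ}, $Q(x)=0$ and $LV(x)>0$.

First we look along the submanifold $\Sigma$ tangent to $W$. By Propositions \ref{levi} and \ref{sigma}, $Q\ge0$ on $\Sigma$, and the derivatives of $Z\vp$ and $(iZ)\vp$ at $x$ vanish in the directions of $W$. As $p\in W$, it follows that $\la\nabla\vp,\nabla Q\ra=0$ at $x$. As $\Sigma$ is totally geodesic, $\nabla^2Q(x)\ge0$ on $W$. When $n=3$ this proves \eqref{three}. In general we still have to show that for every unit vector $e\in T_x\bH^n$ orthogonal to $W$
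\begin{equation}\label{normal}
e(Z\vp)=e\big((iZ)\vp\big)=0,\qquad\nabla^2Q(e,e)\ge0.
\end{equation}

Since $Ze=0$, \eqref{kill} gives $e(Z\vp)=A(e,X)$. The function $\ve\mapsto\Lambda\vp(X+\ve e,Y)$ has a minimum at $0$, and
\[
|(X+\ve e)\wedge Y\wedge p|^2=|X\wedge Y\wedge p|^2+\ve^2|Y\wedge p|^2.
\]
Thus $A(e,X)=0$. In the same way $e\big((iZ)\vp\big)=A(e,Y)=0$.

Next, $t\mapsto\Lambda\vp(tX,Y/t)$ has a minimum at $t=1$, so that $A(X,X)=A(Y,Y)=\nu|X||Y|$. Put
\[
\alpha=\frac{A(X,X)}{|X|^2}=\frac{\nu|Y|}{|X|},\qquad\beta=\frac{A(Y,Y)}{|Y|^2}=\frac{\nu|X|}{|Y|},\qquad\mu=A(e,e).
\]
Then $\alpha\beta=\nu^2$. We have $|X\wedge e\wedge p|\ge\nu|X|$, because $N$ is orthogonal to $X$ and $e$. So $\Lambda\vp(X,te)\ge0$ for all $t$ implies $\alpha\mu\ge\nu^2$. The same holds with $Y,\beta$ in place of $X,\alpha$, and we obtain
\begin{equation}\label{mu}
\mu\ge\beta,\qquad\mu\ge\alpha.
\end{equation}

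Consider the geodesic $x_s=x\cosh s+e\sinh s$, with velocity $e_s=x\sinh s+e\cosh s$. The vectors $X,Y,N,e_s$ are tangent to $\bH^n$ at $x_s$ and mutually orthogonal. Let
\[
\nu(s)=\la\nabla\vp(x_s),N\ra=\nu+O(s),\qquad\eta(s)=\la\nabla\vp(x_s),e_s\ra=\mu s+O(s^2).
\]
Since $x=x_s\cosh s-e_s\sinh s$, we have $\la\nabla\vp(x_s),x\ra=-\eta(s)\sinh s$. The operators $Z$ and $iZ$ annihilate $e$, so \eqref{kill} and \eqref{Zx} give
\[
\frac{Q(x_s)}{\cosh s}=\big(\nabla^2\vp(X,X)+\nabla^2\vp(Y,Y)\big)\cosh s-2|X||Y|\,\nu(s)-\big(|X|^2+|Y|^2\big)\eta(s)\sinh s,
\]
the Hessian being taken at $x_s$. By $\Lambda$-convexity at $x_s$, the sum of the two Hessian terms is at least $2|X||Y|\sqrt{\nu(s)^2+\eta(s)^2}$. Therefore
\begin{align*}
\frac{Q(x_s)}{\cosh s}&\ge\Big(|X||Y|\Big(\nu+\frac{\mu^2}\nu\Big)-\big(|X|^2+|Y|^2\big)\mu\Big)s^2+o(s^2)\\
&=\frac{|X||Y|}\nu(\mu-\alpha)(\mu-\beta)s^2+o(s^2).
\end{align*}
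By \eqref{mu} the coefficient of $s^2$ is nonnegative. As $Q(x)=0$, this proves \eqref{normal}, hence \eqref{three}, and the theorem.
\end{proof}

\section{The proof of Theorem \ref{main}}

Call a bounded convex domain $\Omega$ {\sl regular} if near $\overline\Omega$ there is a smooth, strictly $\Lambda$-convex function $\rho$ that is negative in $\Omega$ and zero on $\partial\Omega$. By convexity $d\rho\ne0$ on $\partial\Omega$, so the boundary is smooth.

\begin{prop}\label{reg}
Suppose $\Omega$ is regular, and $V$ is smooth and strictly $\Lambda$-convex near $\overline\Omega$. If $u>0$ is the first Dirichlet eigenfunction of $-\Delta+V$ on $\Omega$, then $\vp=-\log u$ is strictly $\Lambda$-convex.
\end{prop}

\begin{proof}
First we restate the conclusion so that it becomes stable under perturbation. On the compact set $S$ of triples $(x,X,Y)$ with $x\in\overline\Omega$ and $|X|^2+|Y|^2=1$, consider the continuous functions
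\[
a=\Lambda(-u)(X,Y),\qquad b=(Xu)^2+(Yu)^2.
\]
Over $\Omega$ we have $u\Lambda\vp=a+b/u$. By Hopf's lemma $u=-c\rho$ with $c$ smooth and positive on $\overline\Omega$. So if $x\in\partial\Omega$ and $b=0$, then $X,Y$ are tangent to $\partial\Omega$ and $a=c\Lambda\rho(X,Y)>0$. It follows that $\vp$ is strictly $\Lambda$-convex if and only if
\begin{equation}\label{open}
\text{there is a }\delta>0\text{ such that }\quad a+\frac b{u+\delta}>0\quad\text{on }S.
\end{equation}
Indeed, \eqref{open} is clearly sufficient. Conversely, the compact sets where the inequality fails decrease as $\delta\to0$. A point common to all of them would either lie over $\Omega$ and satisfy $a+b/u\le0$, or lie over $\partial\Omega$ and satisfy $b=0$, $a\le0$.

When the domain, the metric, and the potential vary continuously in the $C^\infty$ topology, the normalized first eigenfunction varies continuously in $C^2$ up to the boundary. This is a standard consequence of the Schauder estimates and the simplicity of the first eigenvalue. Hence \eqref{open} is an open condition.

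Fix $o\in\Omega$ and let $\chi$ be as in \eqref{chi}. We claim that the proposition holds on $B_\ve=\{\chi<\ve^2/2\}$ if $\ve>0$ is small. Multiply the metric by $\ve^{-2}$ and use normal coordinates at $o$. As $\ve\to0$, the metric becomes Euclidean, $B_\ve$ becomes the unit ball, and the rescaled potential $\ve^2V$ tends to $0$. In terms of the new metric the last term in \eqref{Lam} acquires a factor $\ve$, so it disappears in the limit. It therefore suffices to check \eqref{open} for the Euclidean unit ball, with no potential, and with the last term in \eqref{Lam} omitted. The sphere being strictly convex, this amounts to showing that the radial function $\psi=-\log u$ has positive definite Hessian. If $\lambda$ is the eigenvalue,
\[
\psi''+(n-1)\psi'/r=\lambda+\psi'^2,\qquad\psi'(0)=0,\quad\psi''(0)=\lambda/n>0.
\]
At a first zero of $\psi''$ we would have $\psi'>0$ and $\psi'''\le0$, while differentiating the equation gives $\psi'''=(n-1)\psi'/r^2>0$. So $\psi''$ and $\psi'/r$ are positive, and the claim follows.

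Fix such an $\ve$, with $\overline{B_\ve}\subset\Omega$, and for $0\le t\le1$ let
\[
\rho_t=t\rho+(1-t)(\chi-\ve^2/2),\qquad\Omega_t=\{x\in\Omega:\rho_t(x)<0\}.
\]
Each $\rho_t$ is strictly $\Lambda$-convex, negative at $o$, and nonnegative on $\partial\Omega$. Hence the $\Omega_t$ are regular. Their boundaries are radial graphs about $o$, which depend smoothly on $t$ by the implicit function theorem. Let $u_t$ be the normalized first eigenfunction of $-\Delta+V$ on $\Omega_t$, and $I$ the set of $t$ for which $\vp_t=-\log u_t$ is strictly $\Lambda$-convex. We have seen that $I$ is open in $[0,1]$ and contains $0$. If $t\in\overline I$, then $\vp_t$ is $\Lambda$-convex, and $\Delta\vp_t-|\nabla\vp_t|^2+V$ is constant, equal to the eigenvalue. By Theorem \ref{key}, $t\in I$. Thus $I=[0,1]$, and $\Omega_1=\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $f$ from Proposition \ref{def} and a number $C>\max_{\overline\Omega}\chi$. For $k=1,2,\dots$ the function $f+(\chi-C)/k$ is strictly $\Lambda$-convex, negative on $\overline\Omega$, and positive where $\chi>C$. Let $\rho_k$ be a smooth function so close to it in $C^2$ on the ball $\{\chi\le C+1\}$ that $\rho_k$ is strictly $\Lambda$-convex on this ball, negative on $\overline\Omega$, positive on the boundary of the ball, and $f<2C/k$ wherever $\rho_k<0$. Then
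\[
\Omega_k=\{\chi<C+1,\ \rho_k<0\}\supset\Omega
\]
is regular, and any neighborhood of $\overline\Omega$ contains $\Omega_k$ for large $k$.

Let $u_k>0$ be the first eigenfunction of $-\Delta+\chi/k$ on $\Omega_k$, of $L^2$ norm $1$ and extended by $0$. The corresponding eigenvalues are at most $\lambda_1+O(1/k)$. So a subsequence of $u_k$ converges, weakly in $H^1$ and strongly in $L^2$, to a function $v\ge0$ that vanishes off $\overline\Omega$. As $\partial\Omega$ is Lipschitz, $v\in H_0^1(\Omega)$. Since $\int v^2=1$ and $\int|\nabla v|^2\le\lambda_1$, the function $v$ is a positive multiple of $u$. By interior elliptic estimates the convergence is locally $C^2$ in $\Omega$. Proposition \ref{reg} now shows that $\vp=-\log u$ is $\Lambda$-convex.

In particular $\vp$ is convex. It is also real analytic and tends to $\infty$ at $\partial\Omega$, so it cannot be affine on a geodesic segment. Finally, if $X,Y$ are orthonormal principal directions of a regular level set, with curvatures $\kappa_i,\kappa_j$, then $\Lambda\vp(tX,Y/t)\ge0$ reads $t^2\kappa_i+t^{-2}\kappa_j\ge2$. This holds for all $t>0$, whence $\kappa_i\kappa_j\ge1$.
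\end{proof}

\section{The gap, and thin necks}

The two halves of Theorem \ref{gap} are proved separately. In both we normalize $\int u^2=1$ and use the identity
\begin{equation}\label{gs}
\int_\Omega|\nabla(fu)|^2-\lambda_1\int_\Omega(fu)^2=\int_\Omega|\nabla f|^2u^2,
\end{equation}
valid for Lipschitz functions $f$.

\begin{prop}
If $\Omega$ is as in Theorem \ref{main}, then \eqref{gapest} holds.
\end{prop}

\begin{proof}
We use the following comparison theorem \cite{BQ00, AN12}. Let $D$ be a smoothly bounded, strictly convex domain of diameter $d$ in a complete Riemannian manifold, and $\psi\in C^\infty(\overline D)$ satisfy $\mathrm{Ric}+\nabla^2\psi\ge-a$. Then the first nonzero Neumann eigenvalue of $\Delta-\la\nabla\psi,\nabla\cdot\ra$ on $D$ is at least that of $y''+asy'$ on the interval $|s|\le d/2$. For $a\ge0$ the latter is at least $\pi^2d^{-2}e^{-ad^2/8}$, because the weight $e^{as^2/2}$ is between $1$ and $e^{ad^2/8}$.

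By Theorem \ref{main} this applies to $D=\{u>c\}$ for small $c>0$, with $\psi=-2\log u$ and $a=n-1$. Denote the right hand side of \eqref{gapest} by $\sigma$; it is a decreasing function of $d$. Given $w\in C_0^\infty(\Omega)$, write the resulting Poincar\'e inequality on $D$ for $f=w/u$, and let $c\to0$. In view of \eqref{gs} we obtain
\[
\sigma\Big(\int w^2-\Big(\int wu\Big)^2\Big)\le\int|\nabla w|^2-\lambda_1\int w^2.
\]
This extends to all $w\in H_0^1(\Omega)$, and we take for $w$ a second eigenfunction.
\end{proof}

The examples that follow are thin domains with a neck, like those in \cite{S89, B+22}. What needs attention is the curvature.

\begin{prop}
The domains described in the second half of Theorem \ref{gap} exist.
\end{prop}

\begin{proof}
Fix a smooth even function $\beta:\bR\to[0,1]$, equal to $1$ on $[-1/2,1/2]$ and to $0$ off $(-1,1)$. Choose $\eta\in(0,1)$ so small that $h=1-\eta\beta$ satisfies $h''\le(1-\theta)h$. Fix also a smooth concave function $k$ on some interval $[0,a]$, equal to $1$ near $0$ and to $\frac12\sin2(a-s)$ near $a$. For small $\ve>0$ let
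\[
\varrho(s)=\begin{cases}\ve h(s),&|s|\le2,\\ \ve k\big((|s|-2)/\ve\big),&2\le|s|\le2+a\ve.\end{cases}
\]
Then $0\le\varrho\le\ve$, $|\varrho'|\le1$, and $\varrho''\le(1-\theta)\varrho$.

In Fermi coordinates about a geodesic the metric of $\bH^n$ is $dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\omega^2$, $\omega\in S^{n-2}$. Rotate about this geodesic the unit speed curve given by
\[
\sinh r(s)=\varrho(s),\qquad t(0)=0,\qquad t'(s)=\sqrt{1-r'(s)^2}\big/\cosh r(s).
\]
We get a closed embedded hypersurface, which is smooth at its two poles, since near them it coincides with geodesic spheres. The principal curvature in the $\omega$ directions is
\[
\kappa=\sqrt{1-r'^2}\,\coth r=\sqrt{1+\varrho^2-\varrho'^2}\big/\varrho\ge1.
\]
The induced metric is $ds^2+\varrho^2d\omega^2$, so by the Gauss equation the remaining principal curvature $\tilde\kappa$ satisfies $\kappa\tilde\kappa=1-\varrho''/\varrho\ge\theta$. Thus the hypersurface bounds a convex domain $\Omega$ with $\kappa_i\kappa_j\ge\theta$ for $i\ne j$.

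As $\ve\to0$, $t(s)-s\to0$ uniformly on $[-2,2]$. So for small $\ve$ the diameter of $\Omega$ is at most $5$, and
\[
\{\sinh r<\ve,\ 5/4<t<7/4\}\subset\Omega\subset\{\sinh r<\ve\},
\]
while $\sinh r<(1-\eta)\ve$ on the neck $\Omega\cap\{|t|<1/4\}$. In the coordinates $(t,r\omega)$ the metric on $\Omega$ is Euclidean up to a factor $1+O(\ve^2)$. Let $j$ be the first Dirichlet eigenvalue of the unit ball in $\bR^{n-1}$, and $\mu$ the integral of $u^2$ over the neck. The first inclusion gives $\ve^2\lambda_1\le j+o(1)$. Estimating $\int|\nabla u|^2$ on the slices $t=\text{const}$ gives
\[
\ve^2\lambda_1\ge(j-o(1))\big((1-\eta)^{-2}\mu+1-\mu\big).
\]
Hence $\mu\to0$ as $\ve\to0$.

By symmetry $u$ is even in $t$. Let $f=4t$ on the neck and $f=\operatorname{sign}t$ elsewhere. Then $fu$ is orthogonal to $u$, and by \eqref{gs}
\[
\lambda_2-\lambda_1\le\frac{16\mu}{1-\mu}\to0.
\]

Finally, suppose all superlevel sets of $u$ are convex. Pass to the Klein model, centered at $t=r=0$, with first coordinate $x_1=\tanh t$. In this model the superlevel sets are convex in the Euclidean sense, and symmetric under $x_1\mapsto-x_1$. So $u$, extended by $0$, is a nonincreasing function of $|x_1|$ when the other coordinates are fixed. The hyperbolic volume is comparable to Lebesgue measure on $\Omega$, uniformly in $\ve$. It follows that $\mu$ is bounded below by a positive constant, which is false for small $\ve$.
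\end{proof}

\section{A variant}

We return to the space $M=\SL(m,\bC)/\SU(m)$ of ellipsoids, with $m\ge2$ arbitrary and the notation of section 2. Here one can work on the group throughout, and no computation like the one in section 3 is needed.

\begin{thm}\label{var}
Let $\Omega\subset M$ be a bounded convex domain such that $\pi^{-1}\Omega$ has a continuous plurisubharmonic exhaustion function. If $u>0$ is the first Dirichlet eigenfunction of $\Omega$, then $-\log u\circ\pi$ is plurisubharmonic. In particular, $u$ is log-concave.
\end{thm}

For example, let $D\subset\bC^m$ be a bounded pseudoconvex domain, and $\Omega$ the set of ellipsoids $E\in M$ with $\overline E\subset D$, assumed nonempty. It is bounded and open, and it is convex by \cite[Theorem 1.3 and Proposition 2.2]{L26}. If $\psi$ is a continuous plurisubharmonic exhaustion of $D$, then $g\mapsto\max_{|z|\le1}\psi(gz)$ is one of $\pi^{-1}\Omega$. So Theorem \ref{var} applies.

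\begin{proof}
For $X,Y\in T_xM=\fp_x$ we now define $\Lambda\vp(X,Y)=L_{X+iY}\vp(x)$. Thus (strict) $\Lambda$-convexity of $\vp$ means (strict) plurisubharmonicity of $\vp\circ\pi$.

Theorem \ref{key} holds in this setting. Indeed, if $\vp$ is $\Lambda$-convex and $L_Z\vp(x)=0$ with $Z\ne0$, then $Q=L_Z\vp$ has a minimum at $x$. By Proposition \ref{levi} the conditions \eqref{three} are satisfied, and Proposition \ref{obs} contradicts $L_ZV(x)>0$.

Proposition \ref{reg} holds as well. The fields $X+iY$ and $i(X+iY)$ take the values $X$ and $-Y$ at $x$, and so
\[
\Lambda\vp(X,Y)=\nabla^2\vp(X,X)+\nabla^2\vp(Y,Y)+\la\nabla\vp,w(X,Y)\ra,
\]
where $w$ is a $G$-invariant bilinear map of tangent vectors. The last term is linear in $\nabla\vp$, vanishes for $Y=0$, and acquires a factor $\ve$ when the metric is rescaled. Apart from Theorem \ref{key}, the proof of Proposition \ref{reg} needs only one more ingredient: a strictly $\Lambda$-convex function $\chi\ge0$ that vanishes at $o$ and whose Hessian there is the metric. By homogeneity we can assume $o=K$, and then a positive multiple of $gK\mapsto\operatorname{tr}g^*g-m$ will do. With this $\chi$, and $\dim M$ in place of $n$, that proof applies unchanged.

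It remains to approximate $\Omega$. Let $\psi$ be a continuous plurisubharmonic exhaustion of $\pi^{-1}\Omega$. Replacing it by $\max_{k\in K}\psi(gk)$, we can regard it as a function on $\Omega$. It is convex, since $\psi(e^{sX}x)$ is subharmonic and independent of $\operatorname{Im}s$ for $X\in\fp_x$. Average its left translates against a smooth probability density concentrated near the identity of $G$, and add a small multiple of $\chi$. For each large integer $j$ this produces a smooth, strictly $\Lambda$-convex function $\rho_j$ near $\{\psi\le j+1\}$, which differs from $\psi-j$ by less than $1/2$. The domains
\[
\Omega_j=\{\psi<j+1,\ \rho_j<0\}\subset\Omega
\]
are regular, and each compact subset of $\Omega$ is contained in $\Omega_j$ for large $j$. Hence the first eigenvalue of $-\Delta+\chi/j$ on $\Omega_j$ tends to that of $-\Delta$ on $\Omega$. The normalized eigenfunctions belong to $H_0^1(\Omega)$ and, as in section 4, a subsequence converges locally in $C^2$ to a multiple of $u$. Therefore $-\log u$ is $\Lambda$-convex, and by Proposition \ref{levi} it is convex.
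\end{proof}

\end{document}
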